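\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ba}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm i}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\med}{med}

\title{On quenched homogenization of space-time dependent\\ degenerate random flows}
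\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an almost sure invariance principle for diffusions with degenerate, space-time ergodic coefficients. No comparison with time independent coefficients is needed: it is enough that, with positive probability, the medium frozen at a given time be conducting, connected and elliptic somewhere. In particular, first moments of the diffusion matrix and of its inverse suffice in every dimension. When a comparison is available, we obtain convergence in probability without any regularity in time. A counterexample shows that the invariance principle can fail when neither hypothesis holds.
\end{abstract}

\section{Introduction}

We are interested in the large scale behaviour of the solution of
\begin{equation}\label{sde}
X_t=\int_0^t b(r,X_r,\omega)\,dr+\int_0^t\sigma(r,X_r,\omega)\,dB_r ,
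\end{equation}
where $B$ is a Brownian motion and the drift is such that the generator at time $t$ reads
\begin{equation}\label{gen}
L=\tfrac12e^{2V(x,\omega)}\dv\big(e^{-2V(x,\omega)}[a+H](t,x,\omega)\nabla\,\big),\qquad a=\sigma\sigma^*.
\end{equation}
The coefficients are stationary and ergodic in $(t,x)$, $V$ is bounded, $H$ is antisymmetric and $a$ may degenerate. Rhodes \cite{R1} proved that the law of $\varepsilon X_{t/\varepsilon^2}$ converges to that of a Brownian motion, in probability with respect to $\omega$. He assumed that the coefficients are bounded, that $a$ is comparable to a time independent ergodic matrix $\tilde a$, and that $H$, $\partial_tH$ and $\partial_ta$ are dominated by $\tilde a$. The sequel \cite{R2} keeps these hypotheses.

For uniformly elliptic flows, homogenization goes back to \cite{LOY,KO}, and Fehrman \cite{Fe} treats the associated equation for $H\in L^2$. Almost sure (quenched) invariance principles have required more. Fannjiang and Komorowski \cite{FK} ask for a moment of $H$ of order larger than $d+2$, and T\'oth \cite{T18} for one of order larger than $2$ in a static lattice model. In static reversible media with $a\in L^p$ and $a^{-1}\in L^q$, the known conditions are $1/p+1/q<2/d$ for diffusions \cite{CD} and $1/p+1/q<2/(d-1)$ for walks \cite{BS}. For time dependent conductances, see \cite{ACDS,BR}; there too the conditions worsen with $d$. One expects $p=q=1$ to suffice. To our knowledge this was only known for static walks with $d\le2$ \cite{B11}, time dependent walks with $d=1$ \cite{B19}, and periodic reversible diffusions \cite{BM}. Recently T\'oth \cite{T26} reached first moments for static non-reversible walks, with convergence in probability.

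Our main result, Theorem \ref{thA}, is a quenched invariance principle which uses no control by a time independent matrix, no regularity in time and no moment of $a^{-1}$. It covers unbounded coefficients, and gives the first moment statement for diffusions in every dimension (Corollary \ref{cor}). Theorem \ref{thB} contains the theorem of \cite{R1} and removes its hypotheses on time derivatives. One would like to have no hypothesis on the degeneracy at all. Theorem \ref{thC} shows that this is impossible, even for smooth, bounded, positive definite $a$ and $H=V=0$. We do not treat lattice models, and we do not know whether the convergence in Theorem \ref{thB} is always almost sure.

Let us describe the proof. As usual since \cite{KV}, a corrector turns $X$ into a martingale. We only show that this corrector is sublinear in measure, and then prove that the particle avoids the small sets where it is large. The key is the estimate
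\[
\E\int_0^\infty (g\one_S)(t,X_t)\,dt\le C|S|^{2/(d+2)}\qquad\text{for every Borel set }S\subset\R_+\times\R^d .
\]
Here $g$ is a stationary weight carried by the points around which the medium is well connected at all scales. We only need $g$ to be nonzero: by the ergodic theorem along the path, the particle visits such points during every macroscopic time interval.

Several ingredients are borrowed. Weights built from maximal functions were used by Ba and Mathieu \cite{BM} in the periodic case, and the anchored inequalities of \cite{MO} are in the same spirit. The estimate above comes from Stampacchia's truncation method \cite{St}. To dispense with $a^{-1}$, we adapt a compactness argument of De Philippis and Rindler \cite{DR}, which goes back to Allard. The proof of Theorem \ref{thB} combines the commutation property found in \cite{R1} with a truncation close to the relaxed sector condition of \cite{HTV}. The counterexample inserts thinner and thinner obstacles, as in \cite{BBT}, but its mechanism is different.

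\section{Notations, Setup and Main Results}

\begin{definition}
A random medium is a probability space $(\Omega,\mathcal G,\mu)$ with a jointly measurable, measure preserving and ergodic action $(\tau_{t,x})$ of $\R\times\R^d$.
\end{definition}

The same letter denotes a function $f$ on $\Omega$ and the field $f(t,x)=f(\tau_{t,x}\omega)$. On $\Omega$, the derivatives $\nabla$ and $\partial_t$ are written $D$ and $D_t$. The field $x\mapsto f(0,x)$ is called \emph{frozen}, and $\cI$ is the $\sigma$-field of events invariant under space translations. For $f\in L^1(\mu)$, the ergodic theorem \cite[Ch.~6]{Kr} gives almost surely, as $R\to\infty$,
\begin{equation}\label{erg}
f(0,R\,\cdot)\rightharpoonup\mu(f|\cI),\qquad f(R^2\cdot,R\,\cdot)\rightharpoonup\mu(f)\qquad\text{weakly in }L^1_\loc .
\end{equation}
In particular these families are locally equi-integrable. We denote by $\cC$ the set of functions $u$ on $\Omega$ which are smooth in $x$, and such that $u$ and each of its $x$-derivatives are bounded and Lipschitz in $t$, uniformly in $\omega$. Balls are written $\Ba(x,R)$ and $\Ba_R=\Ba(0,R)$, and $\av f_U$ is the mean of $f$ over $U$. We put $|p|_c^2=p\cdot cp$ for a nonnegative matrix $c$.

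Throughout, $V$ is bounded and time independent, $\varrho=e^{-2V}$ has mean one, and $d\pi=\varrho\,d\mu$. The norm and inner product of $L^2(\pi)$ are $|\cdot|_2$ and $(\cdot,\cdot)_2$. We set $K=a+H$, so that the drift dictated by \eqref{gen} is given by $2\varrho\,b\cdot e=\dv(\varrho Ke)$ for $e\in\R^d$.

\begin{assumption}[Regularity]\label{reg}
One of the following holds.

\noindent {\rm(R1)} $\sigma$, $H$ and $b$ are bounded, and $\sigma$ and $b$ are Lipschitz in $x$, uniformly in $(t,\omega)$.

\noindent {\rm(R2)} $\sigma$, $H$ and $V$ are $C^2$ in $x$. Together with their $x$-derivatives of order at most two, $\sigma$ and $H$ are locally bounded in $(t,x)$ for each $\omega$, and $V$ is bounded.
\end{assumption}

The setting of \cite{R1} is contained in (R1). Condition (R2) involves no moment of the derivatives.

\begin{assumption}[Integrability]\label{int}
There is $\beta\in L^1(\mu)$, $\beta\ge1$, such that $(|ap|+|Hp|)^2\le\beta|\sigma^*p|^2$ for all $p\in\R^d$.
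\end{assumption}

Thus $|a|\le\beta$, and we can write $K=\Gamma\sigma^*$ and $K^*=\Gamma'\sigma^*$ with $|\Gamma|,|\Gamma'|\le\beta^{1/2}$. The next assumption concerns the frozen medium only. Put $\hat a=a(\Id+a)^{-1}$, so that $\hat a\le a$ and $\hat a\le\Id$.

\begin{assumption}[Conduction]\label{cond}
There is $\Omega_0\in\cI$ with the following properties.

\noindent {\rm(i)} There are $\gamma_1,\dots,\gamma_d\in L^2(\mu)^d$ such that the currents $J_i=\hat a^{1/2}\gamma_i$ are a.s.\ divergence free in $x$, and $\mu(J_i|\cI)=e_i$ on $\Omega_0$.

\noindent {\rm(ii)} For $\omega\in\Omega_0$, if Lipschitz functions $v_n:\R^d\to[0,1]$ satisfy $|\nabla v_n|_{\hat a(0,\cdot)}\to0$ in $L^2_\loc$, then $v_n(x)-v_n(y)\to0$ in $L^1_\loc(\R^{2d})$.

\noindent {\rm(iii)} $\mu(\Omega_0\cap\{\det a>0\})>0$.
\end{assumption}

Condition (ii) is a qualitative form of irreducibility. Condition (i) is the dual way of saying that the frozen medium has a non-degenerate effective conductivity $\bar a$, where $e\cdot\bar ae=\operatorname{ess\,inf}_{u\in\cC}\mu(|e+Du|^2_{\hat a}\,|\,\cI)$. Indeed, if $\bar a^{-1}$ is bounded on $\Omega_0$, one obtains $\gamma_i$ by projecting $\one_{\Omega_0}\hat a^{1/2}\bar a^{-1}e_i$ on the orthogonal complement of $\hat a^{1/2}D\cC$. No lower bound on $a$ is imposed outside $\Omega_0$.

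\begin{theorem}\label{thA}
Let Assumptions \ref{reg}, \ref{int} and \ref{cond} hold. For $\mu$-almost every $\omega$, the process $X$ does not explode, and $\varepsilon X_{\cdot/\varepsilon^2}$ converges in law in $C(\R_+;\R^d)$ to a Brownian motion. Its covariance matrix $A$, given by \eqref{defA}, is deterministic and positive definite.
\end{theorem}

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{thA} holds under Assumption \ref{reg} as soon as
\[
\mu\big(|a|+|a^{-1}|+|Ha^{-1}H|\big)<\infty .
\]
\end{corollary}

For bounded, uniformly elliptic $a$, this condition is just $H\in L^2$. We turn to media which need not conduct.

\begin{assumption}[Control]\label{ctrl}
Condition {\rm(R1)} holds, and there are a time independent matrix $\tilde a$ and a constant $M$ with
\[
M^{-1}\tilde a\le a\le M\tilde a,\qquad |p\cdot Hq|\le M|p|_{\tilde a}|q|_{\tilde a}\quad(p,q\in\R^d).
\]
Let $-\tilde S$ be the self-adjoint operator on $L^2(\pi)$ associated with the closure of the form $\|u\|_1^2=\frac12\pi(|Du|^2_{\tilde a})$, $u\in\cC$. Every function in the kernel of $\tilde S$ is invariant under space translations.
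\end{assumption}

The form is closable because $\sigma$ is Lipschitz. Assumption \ref{ctrl} follows from the hypotheses of \cite{R1}, and it implies Assumption \ref{int} with a constant $\beta$.

\begin{theorem}\label{thB}
Under Assumption \ref{ctrl}, the law of $\varepsilon X_{\cdot/\varepsilon^2}$ converges in $\mu$-probability to that of a Brownian motion with deterministic, possibly degenerate, covariance.
\end{theorem}

\begin{theorem}\label{thC}
Let $d=2$, $V=H=0$, and let $\Psi:[1,\infty)\to\R_+$ be nondecreasing. There are a random medium and a smooth field $0<a\le\Id$, with $\sigma$ and $b$ bounded and Lipschitz in $(t,x)$, such that:

\noindent {\rm(a)} $\mu(|a^{-1}|^s)<\infty$ for every $s\in(0,1)$;

\noindent {\rm(b)} $\tilde a\,\Id\le a\le M\tilde a\,\Id$ for time independent functions $\tilde a>0$ and $M\ge1$ with $\mu(\Psi(M))<\infty$;

\noindent {\rm(c)} the law of $X_t/\sqrt t$, averaged over $\omega$, has no limit as $t\to\infty$.
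\end{theorem}

Adding independent Brownian coordinates gives an example for every $d\ge2$. So Assumption \ref{cond}(i) cannot be dropped from Theorem \ref{thA}, and the exponent of $a^{-1}$ in Corollary \ref{cor} cannot be lowered. Moreover, in Theorem \ref{thB} no moment condition can replace the boundedness of $M$.

\section{Examples}

\subsection{Integrable coefficients}
Let us prove Corollary \ref{cor}. Assumption \ref{int} holds with $\beta=1+2|a|+2|Ha^{-1}H|$. Take $\Omega_0$ of full measure and $J_i=e_i$; then $|\gamma_i|^2\le1+|a^{-1}|$. Since $\hat a^{-1}$ is locally integrable, the functions in (ii) satisfy $\nabla v_n\to0$ in $L^1_\loc$, and Poincar\'e's inequality applies. Condition (iii) is clear.

\subsection{Moving stripes}
Let $\alpha$ be a smooth stationary ergodic process on $\R$, with values in $[0,1]$, which vanishes on some intervals but not identically. In dimension two, suppose that for some $c>0$,
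\[
a(t,x)\ge c\,\operatorname{diag}\big(1,\alpha(x_1-t)^2\big)\quad\text{whenever }\tau_{t,0}\omega\in\Omega_0,
\]
where $\Omega_0\in\cI$ has positive probability. At other times $a$ may vanish identically. The currents $e_1$ and $\alpha^2e_2/\mu(\alpha^2)$, restricted to $\Omega_0$, give (i). In (ii), $\partial_1v_n\to0$ locally everywhere and $\partial_2v_n\to0$ locally on a vertical strip, which is enough. Condition (iii) holds where $\alpha>0$. When equality holds above, $a$ is singular with positive probability and is comparable to no time independent matrix. With fixed stripes, the same verification makes the chessboard example of \cite{R1} quenched.

\section{Environment as seen from the particle}

For fixed $\omega$, let $\P_{s,x}$ be the law of the diffusion started at $(s,x)$. Put $\P=\P_{0,0}$, $\P_\pi=\int\P\,d\pi$ and $Y_t=\tau_{t,X_t}\omega$.

\subsection{Bounded coefficients}
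In this subsection we assume (R1) and Assumption \ref{int}, and we allow $\sigma$ to be rectangular.

\begin{lemma}\label{chain}
Let $f$ and $c\ge0$ be bounded, and Lipschitz in $x$ uniformly in $t$. Put
\[
w(s,x)=\E_{s,x}\int_s^Tf(r,X_r)\,e^{-\int_s^rc(r',X_{r'})dr'}dr ,
\]
where either $T<\infty$, or $T=\infty$ and $c$ is a large constant. Then $w$ is continuous, and Lipschitz in $x$. Its mollifications in $x$ satisfy $(\partial_s+L)w_\eta\to cw-f$, boundedly and in $L^2_\loc$. If $\Phi'$ is Lipschitz and piecewise $C^1$, and $\zeta$ is Lipschitz with compact support, then
\begin{equation}\label{energy}
\frac d{ds}\int\Phi(w)\zeta\varrho\,dx=\int\Big[\tfrac12\Phi''(w)|\sigma^*\nabla w|^2\zeta+\tfrac12\Phi'(w)\nabla\zeta\cdot K\nabla w+\Phi'(w)(cw-f)\zeta\Big]\varrho\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The regularity of $w$ follows from the usual $L^2$ estimates for the flow of the SDE. For smooth data, $w$ is a classical solution of
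\[
\partial_sw+\tfrac12\dv(a\nabla w)+(b-\tfrac12\dv a)\cdot\nabla w=cw-f .
\]
Mollifying the data preserves the Lipschitz bounds, so this equation always holds in the sense of distributions. Since $a$ is Lipschitz and $\nabla w$ is bounded, Friedrichs' commutator lemma gives the convergence of $(\partial_s+L)w_\eta$. To get \eqref{energy}, apply the chain rule to $w_\eta$, integrate by parts using \eqref{gen}, and let $\eta\to0$.
\end{proof}

Take $\Phi(w)=w$, $c=0$, $f\in C_c^\infty$ and $\zeta\uparrow1$. As $w$ and $\nabla w$ decay rapidly, we find that $\varrho\,dx$ is invariant for $X$. Averaging the starting point over a large ball then shows that $\pi$ is invariant for $Y$. Let $\cL$ be the generator of $Y$ in $L^2(\pi)$. It equals $L+D_t$ on $\cC$, and for $u,v\in\cC$,
\begin{equation}\label{forms}
(\cL u,v)_2=(D_tu,v)_2-\tfrac12\pi(Dv\cdot KDu),\quad (D_tu,u)_2=0,\quad (e\cdot b,v)_2=-\tfrac12\pi(Dv\cdot Ke).
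\end{equation}
For $f\in\cC$ and large $\lambda$, the mollifications of $(\lambda-\cL)^{-1}f$ belong to $\cC$. Lemma \ref{chain} therefore shows that $(\lambda-\cL)\cC$ is dense, that is, \emph{$\cC$ is a core for $\cL$}. Hence $\nabla^\sigma u=\sigma^*Du$ extends to $u\in\mathrm{Dom}(\cL)$, with
\begin{gather}
\tfrac12|\nabla^\sigma u|_2^2=-(\cL u,u)_2,\qquad |(e\cdot b,u)_2|\le\tfrac12|e|\,\pi(\beta)^{1/2}|\nabla^\sigma u|_2,\label{dir}\\
u(Y_t)-u(Y_0)=\int_0^t\cL u(Y_r)\,dr+\int_0^t\nabla^\sigma u(Y_r)\cdot dB_r .\label{ito}
\end{gather}

The next bound is obtained by Davies' method of exponential weights.

\begin{lemma}\label{exit}
Let $\ell>0$ and $\Delta^2\ge N>0$. Let $W(s,x)$ be the $\P_{s,x}$-probability that $|X_r-x|>3\Delta$ for some $r\le s+\ell$ such that $\int_s^r\beta(r',X_{r'})\,dr'\le N$. Then
\[
\int_{\Ba_R}W(s,x)^2dx\le \frac CN\,e^{-\Delta^2/(4N)}\int_s^{s+\ell}\!\!\int_{\Ba_{R+2\Delta}}\beta\,dx\,dr ,
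\]
where $C$ depends only on $d$ and $\sup|V|$.
\end{lemma}

\begin{proof}
Fix $z\in\Ba_R$. Put $U=\Ba(z,2\Delta)$, $T=s+\ell$ and $\nu=\Delta/(2N)$, and let $\mathsf T$ be the exit time from $\overline U$. Let $\psi=\min(1,\operatorname{dist}(\cdot,U))$, and let $c_n\ge0$ be bounded Lipschitz functions which tend to $\nu^2\beta$ in $L^1([s,T]\times U)$. Define $w$ as in Lemma \ref{chain}, with $f=\kappa\psi$ and $c=\kappa\psi+c_n$, so that $0\le w\le1$.

The function $\zeta=(e^{\nu(2\Delta-|x-z|)}-1)_+$ satisfies $|\nabla\zeta|^2\le2\nu^2(\zeta^2+1)\one_U$. We use \eqref{energy} with $\Phi(w)=w^2$ and test function $\zeta^2$. Since $|K\nabla w|^2\le\beta|\sigma^*\nabla w|^2$,
\[
\frac d{ds}\int w^2\zeta^2\varrho\ge\int_U\big(2c_n\zeta^2-\beta|\nabla\zeta|^2\big)w^2\varrho\ge-2\nu^2\int_U\beta\varrho-2\int_U|c_n-\nu^2\beta|\zeta^2\varrho .
\]
Integrate over $[s,T]$, then let $\kappa\to\infty$, and then $n\to\infty$ using the invariance of $\varrho\,dx$. The function $w(s,x)$ becomes $\bar w(x)=\E_{s,x}[\exp(-\nu^2\int_s^{\mathsf T}\beta);\mathsf T<T]$, and $\int\bar w^2\zeta^2\le C\nu^2\int_s^T\!\int_U\beta$. On $\Ba(z,\Delta)$ we have $W\le e^{\nu^2N}\bar w$ and $\zeta\ge e^{\nu\Delta}/3$. Therefore
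\[
\int_{\Ba(z,\Delta)}W^2\le C\Delta^2N^{-2}e^{-\Delta^2/(2N)}\int_s^T\!\!\int_U\beta .
\]
It remains to sum over a maximal $\Delta$-separated set of points $z$.
\end{proof}

Averaging over $\omega$ and letting $R\to\infty$, we obtain
\begin{equation}\label{annexit}
\P_\pi\Big(\sup_{r\le\ell}|X_r|>3\Delta\Big)\le\P_\pi\Big(\int_0^\ell\beta(Y_r)\,dr>N\Big)+C\big(\ell\mu(\beta)/N\big)^{1/2}e^{-\Delta^2/(8N)} .
\end{equation}

\subsection{Unbounded coefficients}
Assume (R2). Consider the event that $\sigma$, $H$ and their $x$-derivatives of order at most two are essentially bounded by $m$ on $[-1,1]\times\Ba_2$. Let $\theta_m$ be the convolution of its indicator with a smooth probability density supported in the unit ball of $\R^{1+d}$. For each $\omega$, we have $\theta_m=1$ on any given compact set when $m$ is large. The coefficients
\[
\sigma_m=\big(\theta_m\sigma,\ (1-\theta_m)\Id\big),\qquad H_m=\theta_m^2H
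\]
satisfy (R1), and $a_m=\sigma_m\sigma_m^*\ge\hat a/2$. They also satisfy Assumption \ref{int}, once $\beta$ has been doubled. We write $X^m$, $Y^m$, $\cL_m$ and $b_m$ for the corresponding objects. Under (R1) we simply put $\theta_m=1$.

The process $X^m$ coincides with $X$ until it leaves $\{\theta_m=1\}$. The bound \eqref{annexit} holds for $X^m$, and its first term is at most $\ell\pi(\beta)/N$ for every $m$. Hence $X$ does not explode and $\P_\pi(X^m\ne X\text{ on }[0,\ell])\to0$, so that $\pi$ is invariant for $Y$. Lemma \ref{exit} is local, and thus remains true.

\section{Poisson's equation}

Fix $e\in\R^d$. In the first three subsections we work under the assumptions of Theorem \ref{thA}. Since $\hat a\le a$, we can write $J_i=\sigma\gamma_i'$ with $|\gamma_i'|\le|\gamma_i|$.

\subsection{Existence of a corrector}

\begin{proposition}\label{corr}
There are $\xi\in L^2(\mu)^d$ and $u_n\in\cC$ such that, with $f_n=(L+D_t)u_n+e\cdot b$, the following holds for almost every $\omega$.

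\noindent {\rm(a)} $\sigma^*\nabla u_n\to\xi$ and $f_n\to0$ in $L^2_\loc(\R^{1+d})$. The first convergence also holds in $L^2_\loc(\R^d)$ at time $0$.

\noindent {\rm(b)} Locally uniformly in $t$, in $\P$-probability,
\begin{equation}\label{chi}
u_n(Y_t)-u_n(Y_0)\to\chi_t:=\int_0^t\xi(Y_r)\cdot dB_r-\int_0^te\cdot b(Y_r)\,dr .
\end{equation}
{\rm(c)} $\mu(\gamma_i'\cdot\xi\,|\,\cI)=0$ for every $i$.
\end{proposition}

\begin{proof}
By \eqref{dir}, $u=(\lambda-\cL_m)^{-1}(e\cdot b_m)$ satisfies $\lambda|u|_2^2+|\nabla^{\sigma_m}u|_2^2\le C$, uniformly in $\lambda$ and $m$. Taking $\lambda$ small and using the core $\cC$, we find $v_m\in\cC$ with
\[
|\sigma_m^*Dv_m|_2\le C,\qquad|\cL_mv_m+e\cdot b_m|_2\le2^{-m}.
\]
Let $\xi$ be a weak limit point of $\xi_m=\theta_m\sigma^*Dv_m$. By Mazur's lemma, some finite convex combination $\xi_n'$ of the $\xi_m$, $m\ge n$, is within $2^{-n}$ of $\xi$ in $L^2$. Let $u_n$ and $f'_n$ be the same combinations of the $v_m$ and of the $\cL_mv_m+e\cdot b_m$. On each compact set, $\sigma^*\nabla u_n=\xi_n'$ and $f_n=f_n'$ for large $n$. Since $|\xi_n'-\xi|_2+|f_n'|_2$ is summable, stationarity gives (a). It\^o's formula and the invariance of $\pi$ give (b). Finally, $J_i$ is divergence free, so
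\[
0=\mu(J_i\cdot Dv_m|\cI)=\mu(\gamma_i'\cdot\xi_m|\cI)+\mu\big((1-\theta_m)J_i\cdot Dv_m|\cI\big).
\]
The last term has $L^1$ norm at most $C|J_i\one_{\{\theta_m<1\}}|_2$, which tends to $0$. This proves (c).
\end{proof}

\subsection{Compactness in the frozen medium}

Here all fields are taken at time $0$. Some sets below are defined by quantifying over Lipschitz functions. By the measurable projection theorem they are measurable up to null sets, and we use measurable subsets of the same probability.

\begin{lemma}\label{compact}
The following holds for almost every $\omega\in\Omega_0$. Let $R_n\to\infty$, and let $v_n:\R^d\to\mathbb C$ be Lipschitz, with $|v_n|\le1$ and
\[
\limsup_nR_n^2\av{|\nabla v_n|_{\hat a}^2}_{\Ba_{kR_n}}<\infty\quad\text{for every }k .
\]
Then $v_n(R_n\cdot)$ is relatively compact in $L^1_\loc$. If it converges to $v$, then $R_n(J_i\cdot\nabla v_n)(R_n\cdot)\to\partial_iv$ in the sense of distributions.
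\end{lemma}

\begin{proof}
Fix an integer $\rho$ and a rational $\eta>0$. Let $N(\omega)$ be the least integer such that $|v|\le1$ and $\int_{\Ba_N}|\nabla v|^2_{\hat a}\le1/N$ imply $\av{|v(x)-v(y)|}_{\Ba_{2\rho}\times\Ba_{2\rho}}\le\eta$. It is finite on $\Omega_0$ by (ii). The proportion of points $z\in\Ba_{kR_n}$ with $N(\tau_{0,z}\omega)>N_0$ tends to $\mu(N>N_0|\cI)$, which is small for large $N_0$. The proportion of those with $\int_{\Ba(z,N_0)}|\nabla v_n|^2_{\hat a}>1/N_0$ tends to $0$. As $\eta$ is arbitrary,
\begin{equation}\label{localosc}
\big\langle\av{|v_n-v_n(x)|}_{\Ba(x,\rho)}\big\rangle_{x\in\Ba_{kR_n}}\to0 .
\end{equation}

Put $w_n(x)=\av{v_n}_{\Ba(x,\rho)}$ and $E_{n,i}(x)=\av{(J_i-e_i)v_n}_{\Ba(x,\rho)}$. The identity $\dv(J_iv_n)=J_i\cdot\nabla v_n$ gives
\begin{equation}\label{divid}
\partial_iw_n=\av{J_i\cdot\nabla v_n}_{\Ba(\cdot,\rho)}-\dv E_{n,i}.
\end{equation}
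We have
\[
|E_{n,i}(x)|\le|\av{J_i-e_i}_{\Ba(x,\rho)}|+\av{|J_i-e_i|^2}_{\Ba(x,\rho)}^{1/2}\av{|v_n-v_n(x)|^2}_{\Ba(x,\rho)}^{1/2}.
\]
By \eqref{localosc} and equi-integrability, the last product tends to $0$ in quadratic mean over $\Ba_{kR_n}$. Hence
\[
\limsup_n\sum_i\av{|E_{n,i}|^2}_{\Ba_{kR_n}}\le\epsilon_\rho^2:=\sum_i\mu\big(|\av{J_i-e_i}_{\Ba_\rho}|^2\,\big|\,\cI\big).
\]
The mean ergodic theorem shows that $\liminf_{\rho\to\infty}\epsilon_\rho=0$ a.s.\ on $\Omega_0$.

Let a tilde denote the rescaling $x\mapsto R_nx$, and let $\zeta\in C_c^\infty$. By \eqref{divid} and the inequality $|J_i\cdot\nabla v_n|\le|\gamma_i||\nabla v_n|_{\hat a}$, we have $\partial_i(\zeta\tilde w_n)=h_{n,i}-\dv(\zeta\tilde E_{n,i})$, where $h_{n,i}$ is bounded in $L^1$ and supported in a fixed compact set. If $\mathcal N$ is the fundamental solution of the Laplacian, then
\[
\zeta\tilde w_n=\sum_i\partial_i\mathcal N*h_{n,i}-\sum_i\partial_i\mathcal N*\dv(\zeta\tilde E_{n,i}).
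\]
The first sum is relatively compact in $L^1_\loc$, because $\nabla\mathcal N\in L^1_\loc$. By Plancherel's theorem, the second has $L^2$ norm at most $C\epsilon_\rho+o(1)$, with $C$ independent of $\rho$. Moreover $\tilde v_n-\tilde w_n\to0$ in $L^1_\loc$ by \eqref{localosc}. Since $\epsilon_\rho$ can be made arbitrarily small, $(\tilde v_n)$ is relatively compact.

If $\tilde v_n\to v$, then $\tilde J_i\tilde v_n\rightharpoonup e_iv$ by \eqref{erg}. Taking the divergence gives the last claim.
\end{proof}

\subsection{Control of the corrector}

\begin{proposition}\label{sublin}
For almost every $\omega$ and all integers $k,R\ge1$, there is $n_0(\omega,k,R)$ with the following property. If $n=n(R)\ge n_0$ and $v_R(t,x)=u_{n}(R^2t,Rx)/R$, then there are constants $c_R$ such that $v_R-c_R\to0$ in measure on $[0,1]\times\Ba_k$ as $R\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: oscillations in space.} Put
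\[
O_{R,n}=\big\langle\min(1,|u_n(0,x)-u_n(0,y)|/R)\big\rangle_{\Ba_R\times\Ba_R},\qquad O_R=\limsup_nO_{R,n}.
\]
We claim that $O_R\to0$ a.s.\ on $\Omega_0$. Choose $n=n(R)$ such that $O_{R,n}\ge O_R-1/R$ and $\int_{\Ba_{R^2}}|\sigma^*\nabla u_n-\xi|^2(0,x)\,dx\le1$. For $\alpha\in\R$, Lemma \ref{compact} applies to $\exp(\ii\alpha u_n(0,\cdot)/R)$. If $v$ is a limit point of the rescaled functions, then $\partial_iv$ is the limit in distributions of
\[
\ii\alpha\exp\big(\ii\alpha u_n(0,Rx)/R\big)\,(\gamma_i'\cdot\xi)(0,Rx).
\]
The exponential converges boundedly in measure. The last factor tends to $0$ weakly in $L^1_\loc$, by Proposition \ref{corr}(c). So $v$ is a constant of modulus one. Hence the characteristic function of $(u_n(0,Rx)-u_n(0,Ry))/R$, for $(x,y)$ uniform in $\Ba_1\times\Ba_1$, tends to $1$. This proves the claim.

\emph{Step 2: oscillations in time.} We have $\varrho\,\partial_tu_n=\varrho f_n-\dv F_n$ with $F_n=\frac12\varrho K(e+\nabla u_n)$. By Proposition \ref{corr}(a), in $L^1_\loc(\R^{1+d})$,
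\[
F_n\to F=\tfrac12\varrho\,\Gamma(\sigma^*e+\xi),\qquad F_n\cdot\nabla u_n\to q=\tfrac12\varrho\,(e\cdot\Gamma'\xi+|\xi|^2),
\]
and $F,q\in L^1(\mu)$. Take $\zeta\in C_c^\infty(\Ba_{2k})$, nonnegative, positive on $\Ba_k$ and of integral one. Put $z_R(t)=\int e^{\ii\alpha v_R(t,x)}\zeta(x)\varrho(Rx)\,dx$. Note that $\int\zeta(x)\varrho(Rx)\,dx\to1$, since $\varrho$ is time independent. If $n_0$ is large enough, an integration by parts gives, up to an error which tends to $0$ in $L^1(0,1)$,
\begin{equation}\label{zprime}
z_R'(t)=\int e^{\ii\alpha v_R}\big[\ii\alpha F(R^2t,Rx)\cdot\nabla\zeta-\alpha^2q(R^2t,Rx)\,\zeta\big]dx .
\end{equation}
By \eqref{erg}, the $z_R$ are equicontinuous. Let $z$ be a uniform limit point.

We show that $|z|=1$. The time averages of $\one_{\Omega_0}$ converge to a function invariant under all translations, hence to $\mu(\Omega_0)>0$. For $\eta>0$, the events $\Omega_0\cap\{O_R\le\eta\text{ for all }R\ge N\}$ increase to $\Omega_0$ by Step 1. So $t\mapsto\tau_{t,0}\omega$ visits one of them with a positive limiting frequency. Increase $n_0$ so that $O_{2kR,n}\le O_{2kR}+1/R$ at $\tau_{R^2t,0}\omega$, for all $t\in[0,1]$ outside a set of measure $1/R$. Then, for large $R$, any given subinterval of $[0,1]$ contains a time at which $|z_R|\ge1-C\eta-o(1)$. Thus $|z|\equiv1$.

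It follows that $e^{\ii\alpha v_R}\to z$ in measure on $[0,1]\times\{\zeta>0\}$. We may now pass to the limit in \eqref{zprime}. Since $\int\nabla\zeta=0$, we get $z'=-\alpha^2\mu(q)z$. As $\mu(q)$ is real and $|z|=1$, the function $z$ is constant. Therefore $\exp(\ii\alpha(v_R(t,x)-v_R(t',x')))\to1$ in measure for every $\alpha$, and we can take for $c_R$ a median of $v_R$.
\end{proof}

\subsection{The controlled case}

\begin{proposition}\label{resolv}
Under Assumption \ref{ctrl}, the functions $u_\lambda=(\lambda-\cL)^{-1}(e\cdot b)$ satisfy $\lambda|u_\lambda|_2^2\to0$ as $\lambda\to0$, and $\nabla^\sigma u_\lambda$ converges in $L^2$ to some $\xi$.
\end{proposition}

\begin{proof}
Let $\mathbb D$ be the Hilbert space obtained by completing $\cC$ for the seminorm $\|\cdot\|_1$. The form $\mathcal B(u,v)=\frac12\pi(Dv\cdot KDu)$ is bounded and coercive on $\mathbb D$, and $l(v)=(e\cdot b,v)_2$ is bounded. Put $\Pi_\delta=\one_{[\delta,\infty)}(-\tilde S)$. By the spectral theorem, $\Pi_\delta$ maps $\mathbb D$ continuously into $L^2$, and tends strongly to the identity of $\mathbb D$ as $\delta\to0$. It commutes with time translations, so $(D_tu,\Pi_\delta u)_2=0$ for $u\in\cC$. By \eqref{forms} and the core property,
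\begin{equation}\label{proj}
-(\cL u,\Pi_\delta u)_2=\mathcal B(u,\Pi_\delta u),\qquad u\in\mathrm{Dom}(\cL).
\end{equation}

Suppose that $w_n\in\mathrm{Dom}(\cL)$, that $\cL w_n+e\cdot b\to0$ in $L^2$, and that $w_n\rightharpoonup u$ in $\mathbb D$. After taking convex combinations, the last convergence is strong. Writing \eqref{proj} for $w_n$, then letting $n\to\infty$ and $\delta\to0$, we obtain $\mathcal B(u,u)=l(u)$. The same argument with $e=0$, applied to the difference of two such sequences, shows that $u$ is unique.

Now $\lambda|u_\lambda|_2^2+\mathcal B(u_\lambda,u_\lambda)=l(u_\lambda)$. So $u_\lambda$ is bounded in $\mathbb D$ and $\lambda u_\lambda\to0$ in $L^2$. Hence $u_\lambda\rightharpoonup u$, and $\lambda|u_\lambda|_2^2+\mathcal B(u_\lambda,u_\lambda)\to\mathcal B(u,u)$. Both claims follow from weak lower semicontinuity and coercivity.
\end{proof}

\section{Occupation times}

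We return to the assumptions of Theorem \ref{thA}.

\begin{lemma}\label{FK}
There are a constant $C$ and a function $g:\Omega\to[0,1]$, uniformly Lipschitz in $x$ and with $\pi(g)>0$, such that for every $\omega$ and every compactly supported Lipschitz function $v:\R^d\to[0,1]$,
\[
\int_{\{v=1\}}g(0,x)\,dx\le C\,|\{v>0\}|^{2/d}\int|\nabla v|^2_{\hat a(0,x)}\,dx .
\]
\end{lemma}

\begin{proof}
Write $\mathcal Mv(x)=\sup_{r>0}\av{|\nabla v|^2_{\hat a}}_{\Ba(x,r)}$, and let ``on half of'' mean on a subset of at least half the measure. Call $x$ \emph{$k$-good} if, for all $R>0$ and all Lipschitz $w:\R^d\to[0,1]$,
\[
\mathcal Mw(x)\le\frac1{kR^2}\ \text{ and }\ w=1\text{ on half of }\Ba(x,R)\quad\Longrightarrow\quad w>0\text{ on half of }\Ba(x,2R).
\]
Let $G_k$ be the event that every point of $\Ba_{1/k}$ is $k$-good. We claim that almost every $\omega\in\Omega_0\cap\{\det a>0\}$ belongs to some $G_k$. Otherwise there are counterexamples $(x_k,R_k,w_k)$ with $x_k\to0$. The function $w_k$ takes each of the values $0$ and $1$ on a fixed proportion of $\Ba(x_k,2R_k)$. Along a subsequence, $R_k\to R\in[0,\infty]$. If $R=0$, this contradicts Poincar\'e's inequality, because $\hat a$ is uniformly elliptic near $0$. If $0<R<\infty$, it contradicts (ii). If $R=\infty$, it contradicts Lemma \ref{compact}, by which $w_k(R_k\cdot)$ has a constant limit point.

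By (iii), we can fix $k$ with $\mu(G_k)>0$. Let $g$ be the convolution in $x$ of $\one_{G_k}$ with a smooth probability density supported in $\Ba_{1/k}$. Every point where $g>0$ is $k$-good.

Let $x$ be $k$-good, with $v(x)=1$ and $\mathcal Mv(x)<\epsilon^2$. Let $\med(R)$ be the largest number $y$ such that $v\ge y$ on half of $\Ba(x,R)$. Apply the definition to $w=\min(1,(v-\med(R)+h)_+/h)$, where $h=\sqrt k\,\epsilon R$. This gives $\med(2R)\ge\med(R)-\sqrt k\,\epsilon R$. Since $\med(R)\to1$ as $R\to0$, summing over dyadic radii yields $\med(R)\ge1-\sqrt k\,\epsilon R$. If $|\Ba_R|=3|\{v>0\}|$, then $\med(R)=0$. For this $R$ we conclude that $\mathcal Mv\ge1/(kR^2)$ on $\{v=1\}\cap\{g>0\}$. The Hardy--Littlewood weak type inequality completes the proof.
\end{proof}

\begin{proposition}\label{occ}
There is a constant $C$ such that, for almost every $\omega$ and every Borel function $W:\R_+\times\R^d\to[0,1]$,
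\[
\E\int_0^\infty(gW)(t,X_t)\,dt\le C\Big(\iint W\,dx\,dt\Big)^{2/(d+2)}.
\]
\end{proposition}

\begin{proof}
Let $\phi\in C_c^\infty(\R^{1+d})$, $0\le\phi\le1$, vanish for $t\ge T$. Define $w$ as in Lemma \ref{chain} for the process $X^m$, with $f=g\phi$ and $c=0$. For $k>0$, the set $\{w\ge k\}$ is compact in $[0,T]\times\R^d$. Put $\mathsf n(k)=\int_0^T\!\int f\one_{\{w>k\}}$. We use \eqref{energy} with $\Phi(0)=0$ and $\Phi'(w)=\min((w-k)_+,h)$, where $h>0$. Since $a_m\ge\hat a/2$,
\begin{equation}\label{band}
h^2\sup_s|\{w(s,\cdot)\ge k+h\}|+\iint_{\{k<w<k+h\}}|\nabla w|^2_{\hat a}\le Ch\,\mathsf n(k).
\end{equation}
Apply Lemma \ref{FK} at each time to $v=\min(1,(w-k-h)_+/h)$. We bound $|\{v>0\}|$ by \eqref{band} at level $k$, and the energy of $v$ by \eqref{band} at level $k+h$. This gives
\[
\mathsf n(k+2h)\le C\big(\mathsf n(k)/h\big)^{1+2/d}.
\]
Let $\mathsf n_0=\iint\phi$ and $k_*=C_1\mathsf n_0^{2/(d+2)}$, with $C_1$ large. Along the levels $k_j=k_*(2-2^{-j})$, induction gives $\mathsf n(k_j)\le2^{-j(d+2)/2}\mathsf n_0$. So $\mathsf n(2k_*)=0$, and $w\le2k_*$ everywhere by \eqref{band} and continuity. The constants do not depend on $m$. Letting $m\to\infty$ proves the estimate for $W=\phi$.

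By monotone convergence it holds for indicators of open sets, and by outer regularity for indicators of Borel sets. For general $W$, write $W=\int_0^1\one_{\{W>y\}}dy$ and use Jensen's inequality.
\end{proof}

\section{Ergodic Theorem}

\begin{theorem}\label{birk}
Let the assumptions of Theorem \ref{thA} or of Theorem \ref{thB} hold. For $f\in L^1(\pi)$, we have $t^{-1}\int_0^tf(Y_r)\,dr\to\pi(f)$, $\P_\pi$-almost surely.
\end{theorem}

\begin{proof}
By Birkhoff's theorem, it is enough to show that an indicator $f$ with $f(Y_t)=f(Y_0)$ a.s.\ for all $t$ is constant. If $h$ is bounded and invariant under space translations, then
\[
\pi(fh)=\E_\pi[f(Y_t)h(Y_t)]=\pi(f\,h\circ\tau_{t,0}).
\]
So $\pi(f|\cI)$ is invariant under time translations, and equals $\pi(f)$. It remains to see that $f=\pi(f|\cI)$ with positive probability, since this forces $\pi(f)\in\{0,1\}$.

Under Assumption \ref{ctrl}, the relation $\cL f=0$ and \eqref{dir} give $\tilde Sf=0$, so $f=\pi(f|\cI)$ a.s. Under Assumption \ref{cond}, put $f_m=(1-\cL_m)^{-1}f$. Then $f_m\to f$ in $L^2$, and $\frac12|\nabla^{\sigma_m}f_m|_2^2=(f-f_m,f_m)_2\to0$. The core property provides $v_m\in\cC$ with $v_m\to f$ and $|Dv_m|_{\hat a}\to0$ in $L^2$. Along a subsequence, both convergences hold a.s.\ in $L^2_\loc(\R^d)$ at time $0$. Applying (ii) to $v_m$ truncated to $[0,1]$, we see that $f(0,\cdot)$ is a.e.\ constant for almost every $\omega\in\Omega_0$. Thus $f=\pi(f|\cI)$ on $\Omega_0$.
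\end{proof}

We shall use the following consequence. If $f\in L^1(\pi)$, then almost surely, as $R\to\infty$,
\begin{equation}\label{unif}
\sup_{0\le s\le t\le2}\Big|R^{-2}\int_{sR^2}^{tR^2}f(Y_r)\,dr-(t-s)\pi(f)\Big|\to0 .
\end{equation}

\section{Invariance principle}

Let $\xi_j$ be given by Proposition \ref{corr} or Proposition \ref{resolv} for $e=e_j$, and define $\chi^j$ as in \eqref{chi}. Then
\[
M^j_t=X^j_t+\chi^j_t=\int_0^t(\sigma^*e_j+\xi_j)(Y_r)\cdot dB_r
\]
is a continuous local martingale. By Theorem \ref{birk}, its matrix of brackets divided by $t$ converges a.s.\ to
\begin{equation}\label{defA}
A_{ij}=\pi\big((\sigma^*e_i+\xi_i)\cdot(\sigma^*e_j+\xi_j)\big).
\end{equation}
By the martingale central limit theorem, for almost every $\omega$, $R^{-1}M_{R^2\cdot}$ converges in law to a Brownian motion with covariance $A$. We must show that $R^{-1}\sup_{t\le R^2}|\chi_t|\to0$, and it is enough to consider integer $R$. The next result is proved in Section \ref{sec:tight}.

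\begin{proposition}\label{tight}
Under the assumptions of Theorem \ref{thA}, for almost every $\omega$, the processes $R^{-1}X_{R^2\cdot}$, $R\in\mathbb N$, are tight in $C([0,1];\R^d)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thA}]
Fix a typical $\omega$, a coordinate $j$, an integer $k$ and $\eta,\delta>0$. We omit the index $j$. Take $n=n(R)$ as in Proposition \ref{sublin}, and so large that
\[
\P\Big(\sup_{t\le R^2}|u_n(Y_t)-u_n(Y_0)-\chi_t|>1\Big)\le1/R .
\]
The set $S_R=\{(t,x)\in[0,R^2]\times\Ba_{kR}:|u_n(t,x)-Rc_R|>\eta R\}$ has measure $o(R^{d+2})$. By Proposition \ref{occ}, $\int(g\one_{S_R})(t,X_t)\,dt=o(R^2)$ in probability. Compare this with \eqref{unif} for $f=g$. With probability tending to one, every subinterval of $[0,R^2]$ of length $\delta R^2$ contains a time $t$ with $(t,X_t)\notin S_R$.

If $X$ stays in $\Ba_{kR}$, the values of $\chi$ at any two such times differ by at most $2\eta R+2$, outside an event of probability $1/R$. Now $\chi_0=0$, and the rescaled versions of $X$ and $\chi=M-X$ are tight. Letting $R\to\infty$, then $\eta,\delta\to0$ and $k\to\infty$, we obtain $R^{-1}\sup_{t\le R^2}|\chi_t|\to0$ in $\P$-probability.

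Finally, if $p\cdot Ap=0$, then $\sum_jp_j\xi_j=-\sigma^*p$. Proposition \ref{corr}(c) gives $0=\mu(J_i|\cI)\cdot p=p_i$ on $\Omega_0$ for every $i$. So $A$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By \eqref{ito}, for each coordinate,
\[
\chi_t=u_\lambda(Y_t)-u_\lambda(Y_0)-\lambda\int_0^tu_\lambda(Y_r)\,dr+\int_0^t(\xi-\nabla^\sigma u_\lambda)(Y_r)\cdot dB_r .
\]
With $\lambda=1/t$, Proposition \ref{resolv} gives $\E_\pi|\chi_t|^2=o(t)$. Since $\beta$ is constant, we may take $N=\beta\ell$ in \eqref{annexit}, and its first term vanishes. As $X$ has stationary increments under $\P_\pi$, this Gaussian bound shows that $R^{-1}X_{R^2\cdot}$ is tight under $\P_\pi$. So is $R^{-1}\chi_{R^2\cdot}$, which therefore tends to $0$ uniformly, in $\P_\pi$-probability.
\end{proof}

\begin{remark}\rm
Under Assumption \ref{ctrl}, condition (i) is necessary for $A$ to be invertible. Let $u$ be as in the proof of Proposition \ref{resolv}. We have $\mathcal B(u,u)=l(u)$, and $\mathcal B(u,w)=l(w)$ for time independent $w\in\cC$. Hence $e\cdot Ae=\pi((e+Dw)\cdot K(e+Du))$, and so $e\cdot Ae\le C\pi(|e+Dw|^2_{\tilde a})$. If $A$ is invertible, the effective conductivity of $\tilde a$ is therefore non-degenerate, and its currents satisfy (i).
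\end{remark}

\section{Tightness}\label{sec:tight}

We prove Proposition \ref{tight}. Fix a large $\Lambda$. For $j\ge0$, put
\[
\ell_j=2^{-j}R^2,\qquad\Delta_j=\Lambda2^{-j/4}R,\qquad N_j=4\pi(\beta)\ell_j .
\]
Call a time $s\in[0,R^2]$ \emph{$j$-fast} if
\[
|X_s|\le20\Lambda R,\qquad\sup_{r\le\ell_j}|X_{s+r}-X_s|>3\Delta_j,\qquad\int_s^{s+\ell_j}\beta(Y_r)\,dr\le N_j .
\]
Let $W_j$ be the function of Lemma \ref{exit} for these parameters. That lemma, \eqref{erg} and the Cauchy--Schwarz inequality give, for $R\ge R_0(\omega,\Lambda)$ and all $j$,
\[
\int_0^{R^2}\!\!\int_{\Ba_{20\Lambda R}}W_j\,dx\,ds\le C\Lambda^dR^{d+2}e^{-c\Lambda^22^{j/2}} .
\]
By the Markov property and Proposition \ref{occ}, with a new constant $c>0$,
\[
\E\int_0^{R^2}g(Y_s)\one_{\{s\text{ is }j\text{-fast}\}}\,ds\le C\Lambda^2R^2e^{-c\Lambda^22^{j/2}} .
\]
Let $\mathcal E_R$ be the event that the last integral is less than $\pi(g)\ell_j/8$ for every $j\ge0$. Then $\P(\mathcal E_R^c)\le C\Lambda^2\sum_j2^je^{-c\Lambda^22^{j/2}}$, which is small for large $\Lambda$. From now on we work on $\mathcal E_R$.

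By Theorem \ref{birk}, there is an a.s.\ finite $\ell_*\ge1$ such that, for $\ell\ge\ell_*$,
\[
\int_{\ell/4}^{\ell/2}g(Y_r)\,dr\ge\pi(g)\ell/8,\qquad\int_0^{2\ell}\beta(Y_r)\,dr\le4\pi(\beta)\ell .
\]
Put $X^*(t)=\sup_{r\le t}|X_r|$. If $\ell_j\ge\ell_*$, some $s\in[\ell_j/4,\ell_j/2]$ is not $j$-fast. Hence $X^*(\ell_j)\le X^*(\ell_{j+1})+3\Delta_j$, provided that $X^*(\ell_{j+1})\le20\Lambda R$. With probability tending to one, $X^*(\ell_*)\le R$. Since $3\sum_{i\ge j}\Delta_i\le19\Delta_j$, a downward induction on $j$ then gives
\begin{equation}\label{start}
X^*(\ell_j)\le X^*(\ell_*)+19\Lambda2^{-j/4}R\le20\Lambda R\qquad\text{for all }j\ge0 .
\end{equation}

Now fix $j$. By \eqref{unif}, with probability tending to one, the following holds in $[0,2R^2]$. The integral of $g(Y)$ over each interval of length $\ell_j/2$ exceeds $\pi(g)\ell_j/8$, and that of $\beta(Y)$ over each interval of length $\ell_j$ is at most $N_j$. For every $t\in[\ell_j/2,R^2]$, some $s\in[t-\ell_j/2,t]$ is then not $j$-fast. So the oscillation of $X$ on $[t,t+\ell_j/2]$ is at most $6\Delta_j$. The interval $[0,\ell_j]$ is covered by \eqref{start}. Thus the modulus of continuity of $R^{-1}X_{R^2\cdot}$ at $2^{-j-1}$ is at most $38\Lambda2^{-j/4}+o(1)$, which proves tightness.\qed

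\section{A counterexample}

The idea is to insert thin layers which slow the particle down at one scale, and whose effect disappears at a larger scale. Such layers need an effective matrix with a very large antisymmetric part. We first show that time dependence can create one.

\subsection{Periodic media}
Let $c$ be a bounded, uniformly elliptic matrix field on $\R\times\R^2$, periodic in all variables. Its effective matrix is defined by $c^{\rm h}p=\av{c(p+\nabla\phi)}$, where $\phi$ is a periodic solution of $\partial_t\phi+\frac12\dv(c(p+\nabla\phi))=0$ and $\av\cdot$ is the mean over a period. A \emph{cell medium} is a smooth, symmetric, positive definite field with an integer period. We use four classical facts \cite{BLP,ZKO}.

(H1) In a cell medium, the displacement at time $t$ divided by $\sqrt t$ is asymptotically Gaussian, uniformly in the starting point. Its covariance is the symmetric part of $c^{\rm h}$, which is at most $\av c$.

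(H2) For fixed periods and ellipticity bounds, $c^{\rm h}$ is continuous under a.e.\ convergence of $c$.

(H3) Let $c(s,y;t,x)$ be smooth, uniformly elliptic and periodic. As $L\to\infty$ along multiples of the period, the effective matrix of $c(t/L^2,x/L;t,x)$ tends to that of the field $(s,y)\mapsto c(s,y;\cdot)^{\rm h}$. This is locally periodic homogenization, with convergence of fluxes, applied to the cell problem.

(H4) If $c$ depends on $x_j$ only, then the values at $c^{\rm h}$ of $1/c_{jj}$, $c_{12}/c_{jj}$, $c_{21}/c_{jj}$ and $\det c/c_{jj}$ are the means of these quantities.

Let $c_1,c_2,\dots$ be finitely many cell media, and let $(\Theta_i)$ be a periodic partition of $\R^3$ into slabs. To \emph{glue} them is to form the cell medium $\sum_i\theta_i(t/L^2,x/L)c_i(t,x)$. Here $(\theta_i)$ is a smooth periodic partition of unity, equal to $(\one_{\Theta_i})$ outside thin transition zones, and time independent if the slabs are. By (H2) and (H3), thin zones and large $L$ make its effective matrix as close as we wish to that of $\sum_i\one_{\Theta_i}c_i^{\rm h}$. Its $C^3$ norm, the largest supremum of a derivative of order at most three, exceeds the largest norm of the $c_i$ by $O(1/L)$.

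Put $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{hall}
For arbitrarily large $\kappa$, the matrix $\Id+\kappa\mathsf J$ is a limit of effective matrices of cell media.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of such limits which have a positive definite symmetric part. Rational changes of the time and space variables show that $\mathcal K$ is invariant under $C\mapsto rPCP^*$, for $r>0$ and $P$ invertible. So, for $s$ symmetric and positive definite, $s+\kappa\sqrt{\det s}\,\mathsf J\in\mathcal K$ if and only if $\Id+\kappa\mathsf J\in\mathcal K$. The set of these $\kappa$ is closed and contains $0$. Suppose that it has a largest element $\kappa$.

Let $h(z)=1+\frac12\operatorname{sgn}\cos2\pi z$ and $k(z)=\operatorname{sgn}\sin2\pi z$. For a small rational $v>0$, consider the travelling wave
\[
s=\frac1h\begin{pmatrix}1&k\\k&k^2+h^2\end{pmatrix},\qquad z=x_1+vt/2 .
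\]
Since $\det s=1$, the field $s+\kappa\mathsf J$ takes finitely many values, all in $\mathcal K$. By gluing and (H2), its effective matrix lies in $\mathcal K$. This matrix is $s^{\rm h}+\kappa\mathsf J$, because a constant antisymmetric part does not change the cell equation.

The corrector $\phi$ of $s$ is a function of $z$, which we take of mean zero. The cell equation says that the flux $(F_1,F_2)$ satisfies
\[
F_1=(p_1+\phi'+kp_2)/h=\av{F_1}-v\phi,\qquad F_2=kF_1+hp_2 .
\]
As $\av h=1$ and $\av k=0$, we get $\av{F_1}=p_1+v\av{h\phi}$ and $\av{F_2}=p_2-v\av{k\phi}$. Moreover $\phi=p_1\mathsf h-p_2\mathsf k+O(v)$, where $\mathsf h$ and $\mathsf k$ are the primitives of $h-1$ and $k$ with mean zero. Hence
\[
s^{\rm h}=\Id+v\av{k\mathsf h}\,\mathsf J+O(v^2),\qquad\av{k\mathsf h}=\av{|\mathsf h|}>0 .
\]
The antisymmetric part gains a term of order $v$, while the symmetric part changes by $O(v^2)$. For small $v$, this contradicts the maximality of $\kappa$.
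\end{proof}

\subsection{Proof of Theorem \ref{thC}}
Starting from $a_0=\Id$, we construct cell media $a_n\le\Id$ of $C^3$ norm less than $2$. They are invariant under the mirror symmetry $x_1\mapsto-x_1$, so $a_n^{\rm h}$ is diagonal. They also satisfy $r_n:=1/(a_n^{\rm h})_{22}<5/4$. Note that $r_n\ge1$ by (H1).

Given $a_{n-1}$, Lemma \ref{hall} provides a cell medium $c$ whose effective matrix $C$ satisfies
\[
1/C_{22}>3/4,\qquad r_{n-1}+C_{11}/\det C<5/4 .
\]
Choose, in this order, a small rational $p$, a number $\eta\ll p^2$, and a small $q$. We glue three times, respecting the mirror symmetry in the first and third steps.

1. Glue $a_{n-1}$ with the constant $q\eta\,\Id$, placed on vertical strips of density $q$. By (H4), the result $a'$ has effective matrix $\operatorname{diag}(\eta',\delta)$, with $\eta'\le2\eta$ and $1/\delta$ close to $r_{n-1}$.

2. Glue $a'$ with $p\,c(pt,x)$, placed on horizontal strips of density $p$. Call the result $a^+$, and its mirror image $a^-$. By (H4), $(a^+)^{\rm h}$ is as close as we wish to the matrix $E$ defined by
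\[
\frac1{E_{22}}=\frac{1-p}\delta+\frac1{C_{22}},\quad\frac{E_{12}}{E_{22}}=\frac{pC_{12}}{C_{22}},\quad\frac{E_{21}}{E_{22}}=\frac{pC_{21}}{C_{22}},\quad\frac{\det E}{E_{22}}=(1-p)\eta'+\frac{p^2\det C}{C_{22}} .
\]
In particular, we can ensure that $(a^\pm)^{\rm h}_{22}<4/7$.

3. Glue $a^+$ and $a^-$ on alternate vertical strips of equal width, and call the result $a_n$. By (H4), $r_n$ is close to
\[
\frac{E_{11}}{\det E}=\frac1{E_{22}}+\frac{p^2C_{12}C_{21}/C_{22}^2}{(1-p)\eta'+p^2\det C/C_{22}} .
\]
For small $p$, $\eta/p^2$ and $q$, this is close to $r_{n-1}+C_{11}/\det C$. So $r_n<5/4$, and the other properties are clearly preserved.

Let $\varphi(t)$ be the expectation of $\cos((X_t-X_0)\cdot e_2/\sqrt t)$. Before step 3, use (H1) to choose $t_n'\ge n$ such that $\varphi(t_n')>e^{-2/7}$ in the media $a^\pm$, from every starting point. In step 3, take the strips so wide and the transition zones so thin that, from a uniform starting point, the particle sees only one of $a^\pm$ up to time $t_n'$ with probability at least $1-1/n$. Then $\varphi(t_n')\ge e^{-2/7}-2/n$ in the medium $a_n$. Since $(a_n^{\rm h})_{22}>4/5$, we can next choose $t_n\ge t_n'$ such that $\varphi(t_n)<e^{-2/5}$ in $a_n$.

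We have $a_n=a_{n-1}$ outside the union $U_n$ of the strips of steps 1 and 2, transition zones included. This set is time independent, its strips have width at least one, and its density is at most $2(p+q)$. Let $\Lambda_n$ bound the ratio
\[
\sup_t\lambda_{\max}(t,x)\big/\inf_t\lambda_{\min}(t,x)
\]
of extreme eigenvalues, for $a_{n-1}$ and $c$ and all $x$. It is known before $p$ and $q$ are chosen. It also bounds this ratio for $a_n$, which is a convex combination with time independent weights. On $U_n$ we have $|a_n^{-1}|=O(1/p)$, except on the strips of step 1, where $|a_n^{-1}|=O(1/(q\eta))$. The implied constants depend only on $a_{n-1}$ and $c$. Taking $p$ and then $q$ small, we can thus make each of the following at most $2^{-n}$ (with $t_0=1$):
\[
\text{the density of the }nt_{n-1}\text{-neighbourhood of }U_n,\qquad\Psi(\Lambda_n)\av{\one_{U_n}},\qquad\av{|a_n^{-1}|^{1-1/n}\one_{U_n}} .
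\]

Let $N_n$ be an integer period of $a_n$ and $U_n$ which is a multiple of $N_{n-1}$. Let $\Omega$ be the projective limit of the tori $\R^3/N_n\mathbb Z^3$, with its Haar measure. Translations act ergodically, because they form a dense subgroup. By the Borel--Cantelli lemma, almost surely, $a_n$ is eventually independent of $n$ on $\R\times\Ba_R$, for every $R$. The limit $a$ is smooth and positive definite, with $C^3$ norm at most $2$. So $b=\frac12\dv a$ is Lipschitz, and so is $\sigma=a^{1/2}$ by \cite[Theorem 5.2.3]{SV}. Summing the last two bounds above gives (a) and (b), with $\tilde a=\inf_t\lambda_{\min}$.

Since the coefficients are uniformly bounded, the particle stays in $\Ba_{nt_n}$ up to time $t_n$ with probability $1-o(1)$. On this ball, $a=a_n$ with probability at least $1-2^{-n}$. Hence, in the medium $a$ and after averaging over $\omega$,
\[
\limsup_n\varphi(t_n)\le e^{-2/5}<e^{-2/7}\le\liminf_n\varphi(t_n').
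\]
This proves (c).\qed

\end{document}
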